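\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{subsection}
\newcommand{\A}{\mathbf A}\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}\newcommand{\Z}{\mathbf Z}
\newcommand{\fa}{\mathfrak a}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mant}{Mant}\DeclareMathOperator{\Groth}{Groth}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\obs}{obs}\DeclareMathOperator{\Rep}{Rep}

\title{A reciprocity law for the cohomology of local shtuka spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $G$ be an adjoint group over a number field. At each finite place, the cohomology of local shtuka spaces makes the representation ring of $\hat G$ act on the elliptic characters of the inner forms of $G$. There is a similar action at the real places. We prove that all these actions agree on the discrete part of the automorphic spectrum, summed over inner forms. We deduce part of Arthur's multiplicity formula for supercuspidal Fargues--Scholze packets. For cuspidal representations that are suitably discrete at two places, we also obtain a global Jacquet--Langlands transfer preserving the Fargues--Scholze parameter at every finite place. There is no restriction on the type of $G$ or on residue characteristics. Neither the local Langlands conjecture nor the fundamental lemma is used.
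\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field with absolute Galois group $\Gamma$ and adele ring $\A$. Let $G$ be a quasi-split adjoint group over $F$, with complex dual group $\hat G$. For a place $v$, each $x_v\in H^1(F_v,G)$ defines an inner form $G_{x_v}$. We write $\Irr_v$ for the disjoint union over $x_v$ of the sets of irreducible admissible representations of $G_{x_v}(F_v)$.

A family $x\in\bigoplus_vH^1(F_v,G)$ defines an adelic group $G_x(\A)$. We call $x$, and any representation of $G_x(\A)$, \emph{coherent} if $x$ comes from $H^1(F,G)$. For a coherent irreducible $\pi$, let $m(\pi)$ be its multiplicity in the space of cusp forms, and let $a(\pi)$ be its coefficient in the discrete part of Arthur's trace formula. The two numbers agree when $\pi$ has a supercuspidal component. For incoherent $\pi$ we set both equal to zero, and we extend $m$ linearly to virtual representations.

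Let $V$ be a representation of $\hat G$. If $v$ is finite, the cohomology of the basic local shtuka spaces attached to $V$ defines an operator $M_V$ on $\Z[\Irr_v]$. For $V$ of highest weight $\mu$, this is the sum over all inner forms of the maps $\Mant_{b,\mu}$ of Hansen, Kaletha and Weinstein \cite{HKW}, with the Weil group action forgotten.

Suppose $v$ is real and $G(F_v)$ has discrete series. The discrete series of all inner forms with a fixed infinitesimal character form a torsor under $X^*(\hat T)/2$, where $\hat T\subset\hat G$ is a maximal torus. We put $M_V\pi=\sum_\lambda\dim V[\lambda]\,(\pi-\lambda)$, and let $M_V$ kill all other standard modules. These real places, together with all finite places, will be called \emph{elliptic}.

Over a function field, the place $v$ is the leg of a global shtuka, and the cohomology does not change as the leg moves. Over a number field there is no known way to move the leg. Our main theorem says that the expected numerical consequence holds anyway. Cuspidal test measures are defined in \S\ref{s:char}; they detect only the values of characters at elliptic elements.

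\begin{thm}\label{main}
Let $v\ne v'$ be elliptic places, and let $f,f'$ be cuspidal test measures at $v,v'$. Let $\sigma$ be an irreducible representation of $G_x(\A^{v,v'})$ for some $x$. Then for every $V$,
\[
\sum_{\pi,\pi'}a(\pi\otimes\pi'\otimes\sigma)\tr(f\mid M_V\pi)\tr(f'\mid\pi')
=\sum_{\pi,\pi'}a(\pi\otimes\pi'\otimes\sigma)\tr(f\mid\pi)\tr(f'\mid M_V\pi'),
\]
where $(\pi,\pi')$ runs over $\Irr_v\times\Irr_{v'}$. Both sums are finite. Their value is unchanged when $V$ is replaced by a $\Gamma$-conjugate.
\end{thm}

To obtain statements about cusp forms, call $\pi_v\in\Irr_v$ \emph{strongly discrete} in either of the following cases.
\begin{itemize}
\item The place $v$ is finite, and the Fargues--Scholze parameter $\varphi_{\pi_v}$ is supercuspidal, meaning that its centralizer $S_v\subset\hat G$ is finite. Let $d(\pi_v)$ be the formal degree, normalized so that the Steinberg representation has degree $1$.
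\item The place $v$ is real, and $\pi_v$ is a discrete series with the infinitesimal character of an algebraic representation of regular highest weight. Put $S_v=\hat T[2]$ and $d(\pi_v)=1$.
\end{itemize}
The representations occurring in the various $M_V\pi_v$ then form a finite set $\Pi_v$, which we call a \emph{packet} (Proposition \ref{packets}). At a finite place, all members of a packet have the same Fargues--Scholze parameter.

Let $\Sigma$ be a finite set of at least two elliptic places, not all real. Fix packets $\Pi_v$ for $v\in\Sigma$, and an irreducible representation $\sigma$ away from $\Sigma$. Let $\Pi$ be the set of all $\bigotimes_{v\in\Sigma}\pi_v\otimes\sigma$ with $\pi_v\in\Pi_v$. The conjectural multiplicity formula \cite{Kot84,Art89}, combined with the Kottwitz conjecture, predicts for $\pi\in\Pi$ and $v\in\Sigma$ that
\begin{equation}\label{prediction}
m(M_V\pi_v\otimes\pi^v)=\sum_\psi\frac1{|S_\psi|}\sum_{s\in S_\psi}\langle s,\pi\rangle\tr(s\mid V).
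\end{equation}
Here $\psi$ runs over hypothetical global parameters, and the centralizer $S_\psi$ embeds into every $S_v$. The following consequences of \eqref{prediction} can be stated without global parameters.

\begin{thm}\label{mult}
Let $\pi\in\Pi$.
\begin{enumerate}
\item The number $m_V(\pi)=m(M_V\pi_v\otimes\pi^v)$ is a nonnegative integer independent of $v\in\Sigma$.
\item There are numbers $m_s(\pi)$, independent of $V$, with
\[ m_V(\pi)=\sum_sm_s(\pi)\tr(s\mid V). \]
Here $s$ runs over the $\Gamma$-stable conjugacy classes of $\hat G$ that meet $S_v$ for every $v\in\Sigma$. In particular $m(\pi)=\sum_sm_s(\pi)$.
\item There is a constant $c=c(\Pi)\geq0$, positive exactly when $\Pi$ has a cuspidal automorphic member, such that
$\sum_{s\text{ central}}m_s(\pi)=c\prod_{v\in\Sigma}d(\pi_v)$
for all coherent $\pi$.
\item Let $\pi$ be coherent and let $u\in\Sigma$ be finite. Summing over the members $\rho$ of $\Pi_u$ that live on the same inner form as $\pi_u$, we have
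\[ \sum_\rho d(\rho)\,m(\rho\otimes\pi^u)=c\,\Big(\sum_\rho d(\rho)^2\Big)\prod_{v\in\Sigma,\,v\neq u}d(\pi_v). \]
\end{enumerate}
\end{thm}

For example, suppose that the indices $[S_v:S_v\cap Z(\hat G)]$ have greatest common divisor $1$. Then only central $s$ occur in (2), so $m(\pi)=c\prod_{v\in\Sigma} d(\pi_v)$ for every coherent $\pi\in\Pi$. In general, (4) shows that the components of a cusp form at $\Sigma\setminus\{u\}$ may be moved freely in their packets, at the cost of a change at $u$.

Our second application is to functoriality.

\begin{thm}\label{JL}
Let $\pi$ be a cuspidal automorphic representation of $G_x(\A)$ which is strongly discrete at the places of a set $\Sigma$ as above. Let $x'$ be coherent, with $x'_v=x_v$ at the archimedean places outside $\Sigma$. For each finite $v$, choose a parabolic subgroup of $G_{x_v}$ attached to the supercuspidal support of $\pi_v$, and assume that $G_{x'_v}$ has an $F_v$-rational parabolic subgroup of the same type. Then there is a cuspidal automorphic representation $\pi'$ of $G_{x'}(\A)$ such that
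\begin{enumerate}
\item $\varphi_{\pi'_v}=\varphi_{\pi_v}$ for every finite place $v$;
\item $\pi'_v\cong\pi_v$ whenever $v\notin\Sigma$ and $x'_v=x_v$;
\item $\pi'_v$ lies in the packet of $\pi_v$ for $v\in\Sigma$.
\end{enumerate}
\end{thm}

The condition on parabolic subgroups is automatic when $G_{x'}$ is quasi-split. In that case nothing is assumed about $\pi_v$ at the finite places outside $\Sigma$, even where $G_x$ fails to be quasi-split.

\subsection{Remarks on the proof, and relation with prior work}

Consider first $G=\mathrm{PGL}_2$ and the standard representation $V$. Suppose $\pi\otimes\pi'\otimes\sigma$ is cuspidal, with $\pi,\pi'$ supercuspidal representations of the split forms at $v,v'$. Let $\rho,\rho'$ be their Jacquet--Langlands transfers. The $\sigma$-part of the spectrum of all inner forms is $\pi\otimes\pi'+\rho\otimes\rho'$. Applying $M_V$ at either place gives $2(\rho\otimes\pi'+\pi\otimes\rho')$. So in this case Theorem \ref{main} expresses the global Jacquet--Langlands correspondence.

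In general we start from the character formula of \cite{HKW}. It says that $M_V$ moves an elliptic conjugacy class inside its stable class, by the weights of $V$ viewed in $H^1(F_v,T)=X_*(T)_{\Gamma_v}$. Whether an adelic conjugacy class is rational is decided by the sum of its local invariants in $X_*(T)_\Gamma$. A weight changes this sum by the same amount at whichever place it is inserted. This proves the identity for the strongly regular terms of the trace formula. We remove the other terms by an Iwahori test function at an auxiliary place, and show that this loses no spectral information.

The obstruction in $X_*(T)_\Gamma$ is the one from the pre-stabilization of Langlands and Kottwitz \cite{Kot86}. Theorem \ref{mult}(2) is a counterpart of the resulting decomposition by endoscopic groups. Locally, Fu \cite{Fu} and Kazhdan--Varshavsky \cite{KV} identified the eigenspaces of Hecke operators on supercuspidal packets with stable and endoscopic characters, and \S\ref{s:packets} follows them. The idea of controlling the trace formula with contracting Iwahori functions goes back to work on base change by Clozel, Flicker and Labesse. For the function field picture, see \cite{Laf,Xue}. When $V$ comes from a Shimura datum, the comparison of a real and a finite place reflects $p$-adic uniformization \cite{RZ}. Van Hoften and Sempliner \cite{vHS} use Hecke operators on $\Bun_G$ to compare different Shimura varieties. No Shimura variety is needed here, so $G$ may be of type $G_2$, $F_4$ or $E_8$, and $F$ is arbitrary.

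For inner forms of $\mathrm{GL}_n$, much more than Theorem \ref{JL} is known \cite{DKV,Bad}. For other groups, weak transfers are obtained by placing a stable cuspidal function at one place \cite{Lab,KS}, and we use that device too. Hansen \cite{Han} has shown that excursion operators are compatible with local transfer between inner forms, by combining \cite{HKW} with Arthur's theory of stable characters. We need only a weaker local statement, and prove it directly with Jacquet modules (Proposition \ref{localJL}).

These results fall short of the full conjectures in three ways. We do not determine the Weil group action in the Kottwitz conjecture. We do not compare Fargues--Scholze parameters with transfer from proper endoscopic groups. Finally, we do not construct the groups $S_\psi$, so \eqref{prediction} itself is not proved.

\section{Review of the objects appearing in the reciprocity law}

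We fix embeddings $\bar F\to\bar F_v$, and write $\Gamma_v\subset\Gamma$ for the decomposition groups. At each finite place we fix a prime $\ell$ different from the residue characteristic, and an isomorphism $\overline{\mathbf Q}_\ell\cong\C$.

\subsection{Inner forms and stable classes}

Let $k$ be $F$ or one of its completions. A $G$-torsor $P$ over $k$ has an automorphism group $G_P$. An isomorphism of torsors induces an isomorphism of these groups, unique up to conjugation by a $k$-point. Thus the conjugacy classes and representations of $G_x(k)$ are canonically attached to $x\in H^1(k,G)$. The same holds for $G_x(\A)$, using integral trivializations at almost all places.

For a connected reductive group $H$ over $F_v$, Kottwitz \cite{Kot86} defines a functorial map $\kappa:H^1(F_v,H)\to\pi_1(H)_{\Gamma_v}$. It is a bijection onto the torsion subgroup if $v$ is finite or $H$ is a torus. The adjoint group $G$ satisfies the Hasse principle, and $x$ is coherent if and only if $\sum_v\kappa(x_v)=0$ in $\pi_1(G)_\Gamma$ \cite[Proposition 2.6]{Kot86}.

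Let $Y(k)$ be the set of isomorphism classes of pairs $y=(P,\gamma)$, where $\gamma\in G_P(k)$ is strongly regular. This is the disjoint union of the sets of strongly regular conjugacy classes in all inner forms. A \emph{stable class} $\fa\subset Y(k)$ consists of the pairs isomorphic over $\bar k$ to a given one. Their centralizers are canonically identified with a single torus $T=T_\fa$. Twisting defines a simply transitive action $y\mapsto y+h$ of $H^1(k,T)$ on $\fa$.

For $k=F_v$, twisting by $h$ adds the image of $\kappa(h)$ to the Kottwitz invariant of $P$. We call $\fa$ elliptic if $T$ is anisotropic. Then $H^1(F_v,T)=X_*(T)_{\Gamma_v}$, so $y+\lambda$ is defined for every $\lambda\in X_*(T)$. An elliptic stable class meets every inner form \cite[\S10]{Kot86}.

A cocharacter $\lambda$ of $T$ determines a Weyl orbit in $X^*(\hat T)$, so the weight multiplicity $\dim V[\lambda]$ is well defined. Put $\varepsilon(\lambda)=(-1)^{\langle2\rho_G,\lambda\rangle}$. This is a character of $\pi_1(G)_\Gamma$, that is, an element of $Z(\hat G)^\Gamma$. For finite $v$, the Kottwitz sign of an inner form is
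\begin{equation}\label{sign}
e(G_x)=(-1)^{\operatorname{rk}G_x-\operatorname{rk}G}=\varepsilon(\kappa(x)),
\end{equation}
where $\operatorname{rk}$ denotes the split rank \cite{Kot83}, \cite[Lemma A.2.1]{HKW}. We write $e(y)=e(G_P)$ for $y=(P,\gamma)$.

\subsection{Characters and orbital integrals}\label{s:char}

Let $\cH_v$ be the direct sum over $x\in H^1(F_v,G)$ of the spaces of smooth compactly supported measures on $G_x(F_v)$. At archimedean places we require finiteness under a maximal compact subgroup. An element $f\in\cH_v$ has orbital integrals $O_y(f)$ for $y\in Y(F_v)$. They depend only on a Haar measure on the centralizer. We use the same measure throughout a stable class, of volume $1$ if the class is elliptic.

For functions on the elliptic part of $Y(F_v)$, put
\[
\langle\Theta,\Theta'\rangle=\sum_T|W(T,G)(F_v)|^{-1}\int_{T(F_v)}|D(t)|\sum_{y\in\fa(t)}\Theta(y)\Theta'(y)\,dt .
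\]
Here $T$ runs over the stable classes of anisotropic maximal tori, $D$ is the Weyl discriminant, and $\fa(t)$ is the stable class of $t$. The integral converges for characters and orbital integrals, because these are bounded after multiplication by $|D|^{1/2}$.

For finite $v$, we call $f$ \emph{cuspidal} if its nonelliptic strongly regular orbital integrals vanish. It is equivalent that its trace vanish on all properly parabolically induced representations. For real $v$, we reserve the word for linear combinations of pseudocoefficients of discrete series \cite{CD}; these have the same two properties. For cuspidal $f$, the Weyl integration formula reads
\begin{equation}\label{weyl}
\tr(f\mid\pi)=\langle\Theta_\pi,O(f)\rangle .
\end{equation}
We use two standard facts \cite{Kaz}, \cite[Theorem 5.1]{Art93}.
\begin{enumerate}
\item[(K1)] For finite $v$, the functions $O(f)$ on the elliptic classes, with $f$ cuspidal, are exactly the restrictions of virtual characters with complex coefficients.
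\item[(K2)] A discrete series $\pi$ has a pseudocoefficient $f_\pi$, and $O(f_\pi)=\overline{\Theta}_\pi$ on the elliptic classes. For two discrete series we have $\langle\Theta_{\pi'},\overline\Theta_\pi\rangle=\delta_{\pi,\pi'}$.
\end{enumerate}
If $\pi$ is strongly discrete, then
\begin{equation}\label{isolated}
\tr(f_\pi\mid\pi')=\delta_{\pi,\pi'}\quad\text{for every irreducible unitary }\pi'.
\end{equation}
At a finite place this holds because $\pi$ is supercuspidal. At a real place, the trace vanishes unless $\pi'$ has the infinitesimal character of $\pi$. By \cite{SR}, a unitary representation of the identity component with that infinitesimal character is a module $A_{\mathfrak q}(\lambda)$. Regularity of the highest weight forces $\mathfrak q$ to be a Borel subalgebra, so $\pi'$ is a discrete series.

\subsection{The cohomology of local shtuka spaces}

Let $k$ be a $p$-adic field and $H$ any connected reductive group over $k$. Fargues and Scholze attach a semisimple parameter $\varphi_\pi$ to each irreducible representation of $H(k)$, compatibly with normalized parabolic induction \cite[Theorem I.9.6]{FS}. They also construct a map from the spectral Bernstein center $\mathcal Z^{\mathrm{spec}}(H)$ to the Bernstein center, under which $z$ acts on $\pi$ by $z(\varphi_\pi)$. Distinct semisimple parameters give distinct characters of $\mathcal Z^{\mathrm{spec}}(H)$.

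Let $b\in H^1(k,H)$, regarded as a basic element of $B(H)$. Let $\mu$ be a dominant cocharacter whose image in $\pi_1(H)_{\mathrm{Gal}(\bar k/k)}$ is $\kappa(b)$. The cohomology of the local shtuka space for $(H,b,\mu)$ gives a map
\[ \Mant_{b,\mu}:\Groth(H_b(k))\to\Groth(H(k)). \]
In terms of Hecke operators on $\Bun_H$, it sends $\rho$ to the class of $i_1^*T_{V_\mu^\vee}i_{b*}\rho$ \cite[Proposition 6.4.5]{HKW}.

\begin{thm}[Hansen--Kaletha--Weinstein]\label{HKW}
\leavevmode
\begin{enumerate}
\item Let $y$ be a strongly regular class in $H(k)$ whose centralizer $T$ is anisotropic modulo the center. Then
\[ \Theta_{\Mant_{b,\mu}\rho}(y)=(-1)^{\langle2\rho_H,\mu\rangle}\sum_{\lambda\in X_*(T)}\dim V_\mu[\lambda]\,\Theta_\rho(y+\lambda), \]
and the sign equals $e(H)e(H_b)$.
\item For each test measure $f$ on $H(k)$ there is a test measure $f'$ on $H_b(k)$ with $\tr(f'\mid\rho)=\tr(f\mid\Mant_{b,\mu}\rho)$ for all $\rho$.
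\item If $\rho$ is irreducible, every irreducible representation occurring in $\Mant_{b,\mu}\rho$ has parameter $\varphi_\rho$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are \cite[Theorems 6.5.2 and 6.5.3]{HKW}, which are unconditional. In (1), each weight of $V_\mu$ defines a class in $H^1(k,T)$, and twisting by it carries $y$ to a conjugacy class of $H_b(k)$. Part (3) holds because Hecke operators commute with excursion operators; see \cite[\S6.5]{HKW} and \cite[\S IX.7]{FS}.

Taking $H=G_x$ for all $x$ defines $M_{V_\mu}$ on $\Z[\Irr_v]$. It lowers the Kottwitz invariant by $\mu$. We extend the definition linearly to $V\in R=R(\hat G)\otimes\C$. The identifications $\Bun_{G_x}\cong\Bun_G$ are Hecke equivariant, so $M_V$ is induced by $T_{V^\vee}$ on the single stack $\Bun_G$.

\section{Hecke transfer maps}

\subsection{The operator on stable classes}

\begin{dfn}
Let $v$ be an elliptic place. For a function $\Theta$ on the elliptic part of $Y(F_v)$, put
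\[ (\tau_V\Theta)(y)=\sum_{\lambda\in X_*(T)}\varepsilon(\lambda)\dim V[\lambda]\,\Theta(y+\lambda), \]
where $T$ is the centralizer of $y$.
\end{dfn}

This is an action of the ring $R$. Reindexing the sum over each stable class gives
\begin{equation}\label{adjoint}
\langle\tau_V\Theta,\Theta'\rangle=\langle\Theta,\tau_{V^\vee}\Theta'\rangle .
\end{equation}
A character $\chi$ of $H^1(F_v,T)$ is a $\Gamma_v$-fixed point of the dual torus of $T$. On functions on the stable class that transform by $\chi$, the operator $\tau_V$ acts by $\tr(\varepsilon\chi\mid V)$. Hence
\begin{equation}\label{stable}
\tau_V\Theta=\dim V\cdot\Theta\ \text{ for all }V
\quad\Longleftrightarrow\quad
\Theta(y+\lambda)=\varepsilon(\lambda)\Theta(y)\ \text{ for all }y,\lambda .
\end{equation}
At a finite place, Theorem \ref{HKW}(1) says that $\Theta_{M_V\pi}=\tau_V\Theta_\pi$ on the elliptic classes.

\subsection{Real places}

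Let $v$ be a real elliptic place. Consider triples $(P,T,B)$, where $T\subset G_P$ is an anisotropic maximal torus and $B\supset T_\C$ is a Borel subgroup over $\C$. Any two triples become isomorphic over $\C$. The resulting isomorphism of tori is real, since complex conjugation acts by $-1$ on both character lattices. So the isomorphism classes of triples form a torsor under $H^1(\R,T)=X_*(T)/2$, a group which $B$ identifies with $X^*(\hat T)/2$.

Fix an irreducible algebraic representation $\xi$ of $G_\C$. The discrete series of all inner forms with the infinitesimal character of $\xi$ are indexed by these isomorphism classes. An elliptic $y=(P,\gamma)$ and a Borel subgroup $B$ containing $\gamma$ define a class $[y,B]$. Harish-Chandra's formula, in the form used in \cite[\S7]{Kot90}, is
\[
\Theta_\pi(y)=(-1)^{q(\pi)}\sum_{B\,:\,[y,B]=\pi}\Phi_B(\gamma),
\qquad
\Phi_B(\gamma)=\frac{\xi_B(\gamma)}{\prod_{\alpha>_B0}(1-\alpha(\gamma)^{-1})}.
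\]
Here $\xi_B$ is the highest weight and $q(\pi)$ is the number of noncompact positive roots.

\begin{lem}\label{real}
For a discrete series $\pi$ we have $\Theta_{M_V\pi}=\tau_V\Theta_\pi$ on the elliptic classes.
\end{lem}

\begin{proof}
The set of Borel subgroups containing $\gamma$, and the numbers $\Phi_B(\gamma)$, depend only on the stable class. We have $[y+\lambda,B]=[y,B]+\lambda_B$, where $\lambda_B\in X^*(\hat T)$ corresponds to $\lambda$ through $B$. Therefore
\[
(\tau_V\Theta_\pi)(y)=\sum_{\lambda\in X^*(\hat T)}\varepsilon(\lambda)(-1)^{q(\pi)}\dim V[\lambda]\sum_{B\,:\,[y,B]=\pi-\lambda}\Phi_B(\gamma).
\]
Twisting by $\lambda(-1)$ changes the compactness of a root $\alpha$ exactly when $\langle\alpha,\lambda\rangle$ is odd. So $\varepsilon(\lambda)(-1)^{q(\pi)}=(-1)^{q(\pi-\lambda)}$, as required.
\end{proof}

\begin{pro}\label{test}
Let $v$ be an elliptic place and let $f\in\cH_v$ be cuspidal. There is a cuspidal $h_Vf\in\cH_v$ such that
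\[ O(h_Vf)=\tau_{V^\vee}O(f)\quad\text{and}\quad\tr(h_Vf\mid\pi)=\tr(f\mid M_V\pi)\ \text{ for all }\pi\in\Irr_v. \]
\end{pro}

\begin{proof}
Let $v$ be finite. The operator $\tau_{V^\vee}$ preserves the restrictions of virtual characters, so (K1) provides $h_Vf$ with the stated orbital integrals. The identity of traces follows from \eqref{weyl} and \eqref{adjoint}.

Let $v$ be real. Put $h_Vf_\pi=\sum_\lambda\dim V[\lambda]f_{\pi+\lambda}$. The orbital integrals are correct by (K2) and Lemma \ref{real}. The traces agree on discrete series by definition, and both vanish on every other standard module.
\end{proof}

\subsection{Packets}\label{s:packets}

We write $x(\pi)$ for the inner form on which $\pi$ lives. We give $\C[\Irr_v]$ the Hermitian form for which $\Irr_v$ is orthonormal.

\begin{pro}\label{packets}
Let $\pi_v$ be strongly discrete. Let $\Pi_v$ be the set of representations occurring in some $M_V\pi_v$.
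\begin{enumerate}
\item The set $\Pi_v$ is finite and consists of strongly discrete representations. For a representation $V$, the operator $M_V$ acts on $\Z[\Pi_v]$ by a nonnegative matrix, whose transpose is the matrix of $M_{V^\vee}$.
\item There is an orthogonal decomposition $\C[\Pi_v]=\bigoplus_se_s\C[\Pi_v]$, indexed by the conjugacy classes of $\hat G$ that meet $S_v$. Here $e_s$ is the projector onto the subspace on which each $M_V$ acts by $\tr(s\mid V)$.
\item For $z\in Z(\hat G)^{\Gamma_v}$, the image of $e_z$ is the line spanned by
\[ \theta_v^z=\sum_{\pi\in\Pi_v}\langle z,\kappa(x(\pi))\rangle\,d(\pi)\,\pi . \]
\item The set $\Pi_v$ has a member on every inner form.
\end{enumerate}
\end{pro}

We abbreviate $\theta_v^1$ to $\theta_v$.

\begin{proof}
For real $v$, the set $\Pi_v$ is the whole torsor under $X^*(\hat T)/2$. Parts (1)--(3) are Fourier analysis on that group, whose dual is $\hat T[2]$. Part (4) holds because every inner form has an anisotropic maximal torus. Assume from now on that $v$ is finite.

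We recall the following from \cite[\S X.2]{FS}. The parameter of $\pi_v$ defines a connected component $BS_v$ of the stack of parameters. The compact objects in the corresponding summand of the category of sheaves on $\Bun_G$ are the finite sums of shifts of the representations with this parameter. These are supercuspidal and live on basic strata. The category $\Rep(S_v)$ acts on this summand, and the Hecke operators act through restriction to $S_v$.

Write $\delta*\pi=\bigoplus_{\pi'}K_\delta(\pi',\pi)\otimes\pi'$, with $K_\delta(\pi',\pi)$ a graded vector space. Let $\mathrm{reg}$ be the regular representation of $S_v$. The condition $K_{\mathrm{reg}}(\pi',\pi)\ne0$ is an equivalence relation, because $\Rep(S_v)$ is semisimple and rigid. Its classes are finite. Let $\Pi'$ be the class of $\pi_v$.

The action of $R$ on $\C[\Pi']$ factors through the class functions on $S_v$. By (K2) and \eqref{adjoint}, the transpose of $M_V$ is $M_{V^\vee}$. This gives (2) for $\Pi'$.

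Next we claim that
\begin{equation}\label{degree}
d(M_V\pi)=\dim V\cdot d(\pi)\qquad(\pi\in\Pi'),
\end{equation}
where $d$ is extended linearly. Let $X$ be a regular elliptic element of the Lie algebra of $G_{x(\pi)}$. For small $t\in F_v^\times$, the local character expansion writes $\Theta_\pi(\exp t^2X)$ as a polynomial in $|t|^{-1}$. Its constant term is $(-1)^{\operatorname{rk}G_{x(\pi)}}d(\pi)$ \cite{HC,Rog}. Scaling $X$ commutes with twisting by $H^1(F_v,T)$. So we may compare constant terms in $\Theta_{M_V\pi}=\tau_V\Theta_\pi$, and \eqref{sign} gives \eqref{degree}.

Now we use a Perron--Frobenius argument, familiar from the theory of fusion categories. Let $N$ and $N^+$ be the matrices, indexed by $\Pi'$, of Euler characteristics and of total dimensions of the spaces $K_{\mathrm{reg}}(\pi',\pi)$. Then $N\le N^+$ entrywise, and every entry of $N^+$ is positive. We also have $(N^+)^2=|S_v|N^+$ and $N=|S_v|e_1$. Let $p$ be a column of $N^+$, and regard $d$ as a row vector. By \eqref{degree} we have $dN=|S_v|d$, so
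\[ |S_v|\,dp=dNp\le dN^+p=|S_v|\,dp . \]
The entries of $d$ and $p$ are positive, so $N=N^+$. Thus every $K_\delta(\pi',\pi)$ lies in even degrees.

It follows that the matrices $M_V$ are nonnegative. Every irreducible representation of $S_v$ occurs in some representation of $\hat G$, so $\Pi_v=\Pi'$. This proves (1) and (2).

The idempotent $e_1$ has positive entries, so it has rank one by the Perron--Frobenius theorem. Its image contains $\theta_v$, by \eqref{degree} and (1). Since $M_{V_\mu}$ lowers $\kappa$ by $\mu$, multiplication by $\pi\mapsto\langle z,\kappa(x(\pi))\rangle$ carries the image of $e_1$ onto that of $e_z$. This proves (3).

Finally, $H^1(F_v,G)$ is dual to $Z(\hat G)^{\Gamma_v}$. The orthogonality of the $\theta_v^z$ therefore says that $\sum_{x(\pi)=x}d(\pi)^2$ is independent of $x$. This proves (4).
\end{proof}

\section{The trace formula for all inner forms}

\subsection{The simple trace formula}

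Let $f=\bigotimes f_v$ with $f_v\in\cH_v$, where almost every $f_v$ is the unit of the spherical Hecke algebra of the trivial form. Put
\[ I(f)=\sum_\pi a(\pi)\tr(f\mid\pi). \]
This is the sum, over the finitely many coherent forms on which $f$ is supported, of the discrete parts of their trace formulas \cite[\S4]{Art88}. We need three properties.
\begin{itemize}
\item Only unitary $\pi$ occur, and the sum converges absolutely \cite{FLM}.
\item Only finitely many $\pi$ occur with given level, infinitesimal character and archimedean $K$-type \cite[Lemma 4.1]{Art88}.
\item If $\pi$ has a supercuspidal component then $a(\pi)=m(\pi)$. Indeed, the terms other than the discrete spectrum are parabolically induced, and a discrete automorphic representation with a supercuspidal component is cuspidal.
\end{itemize}

For a stable class $\fa\subset Y(F)$ whose torus $T$ is anisotropic over $F$, put
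\[ J_\fa(f)=\vol\big(T(F)\backslash T(\A)\big)\sum_{y\in\fa}O_y(f). \]

\begin{thm}[Arthur]\label{simple}
Suppose that $f$ is cuspidal at two places, and is supported on strongly regular elements at a third. Then $I(f)=\sum_\fa J_\fa(f)$.
\end{thm}

This is \cite[Theorem 7.1]{Art88}, summed over inner forms. The support condition leaves only strongly regular classes on the geometric side. Their coefficients are the stated volumes if they are elliptic over $F$, and are zero otherwise \cite[Theorem 8.2]{Art86}.

Fix $y_0\in\fa$, and let $\fa(\A)=y_0+\bigoplus_vH^1(F_v,T)\subset\prod_vY(F_v)$. Define
\[ \obs:\fa(\A)\to X_*(T)_\Gamma,\qquad y_0+(h_v)_v\mapsto\sum_v\kappa(h_v). \]
By Tate--Nakayama duality, the map $\fa\to\fa(\A)$ has image $\obs^{-1}(0)$, and its nonempty fibers have cardinality $|\ker^1(F,T)|$. So there is a constant $C_\fa$, independent of $f$, with
\begin{equation}\label{prestab}
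J_\fa(f)=C_\fa\sum_{y\in\fa(\A),\ \obs(y)=0}\ \prod_vO_{y_v}(f_v).
\end{equation}
The product vanishes for all but finitely many $y\in\fa(\A)$ \cite[\S7]{Kot86}.

\subsection{Removing the auxiliary place}

\begin{pro}\label{separate}
Let $\Delta$ be a finite set of elliptic places. Let $f_\Delta$ be a finite sum of products $\bigotimes_{v\in\Delta}f_v$, each of which is cuspidal at two places and at every real place of $\Delta$. Suppose that $J_\fa(f_\Delta\otimes f^\Delta)=0$ for all $\fa$ and all $f^\Delta$. Then for every irreducible representation $\sigma$ of any $G_x(\A^\Delta)$, the finite sum
\[ c(\sigma)=\sum_{\pi_\Delta}a(\pi_\Delta\otimes\sigma)\tr(f_\Delta\mid\pi_\Delta) \]
vanishes.
\end{pro}

\begin{proof}
A cuspidal measure at a real place detects only finitely many infinitesimal characters. So the sum is finite, and it stays finite if one nonarchimedean component of $\sigma$ is allowed to vary with bounded level.

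Fix $\sigma$. Choose a finite place $w\notin\Delta$ at which $G$ is split, $x_w$ is trivial and $\sigma_w$ is spherical. Let $g_\lambda$ be one of the Iwahori test measures of Lemma \ref{iwahori}. It is supported on strongly regular elements, so Theorem \ref{simple} gives
\[ I(f_\Delta\otimes g_\lambda\otimes f^{\Delta,w})=0\quad\text{for all }f^{\Delta,w}. \]
As a function of $f^{\Delta,w}$, the left side is an absolutely convergent combination of traces of irreducible unitary representations. These are linearly independent \cite[Lemma 6.1]{LL}. Hence
\[ \sum_\rho c(\rho\otimes\sigma^w)\tr(g_\lambda\mid\rho)=0 \]
for every $\lambda$. Here $\rho$ runs over the irreducible representations of $G(F_w)$ with Iwahori-fixed vectors, and only finitely many coefficients are nonzero. By Lemma \ref{iwahori}, the coefficient of each spherical $\rho$ vanishes. Take $\rho=\sigma_w$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

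Take $\Delta=\{v,v'\}$ and $f_\Delta=h_Vf\otimes f'-f\otimes h_Vf'$. By Proposition \ref{test}, the two sums in the theorem are finite and their difference is $c(\sigma)$. It remains to check the hypothesis of Proposition \ref{separate}.

Fix $\fa$ and $f^\Delta$, and put $\phi=f\otimes f'\otimes f^\Delta$. If $\fa$ fails to be elliptic at $v$ or at $v'$, then all the relevant orbital integrals vanish by cuspidality. Assume that it is elliptic at both.

For $\lambda\in X_*(T)$, let $\lambda_v\in\bigoplus_wH^1(F_w,T)$ be the class of $\lambda$ placed at $v$, and let $\bar\lambda$ be its image in $X_*(T)_\Gamma$. Then $\obs(y-\lambda_v)=\obs(y)-\bar\lambda$. By \eqref{prestab} and Proposition \ref{test},
\begin{align*}
J_\fa(h_Vf\otimes f'\otimes f^\Delta)
&=C_\fa\sum_{\lambda}\varepsilon(\lambda)\dim V[\lambda]\sum_{\obs(y)=0}O_{y-\lambda_v}(\phi)\\
&=C_\fa\sum_{\lambda}\varepsilon(\bar\lambda)\dim V[\lambda]\sum_{\obs(y)=-\bar\lambda}O_y(\phi).
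\end{align*}
The last expression does not refer to $v$. The same calculation at $v'$ gives the same result, so $J_\fa(f_\Delta\otimes f^\Delta)=0$.

The last expression also depends on $V$ only through the image of its multiset of weights in $X_*(T)_\Gamma$. This image is the same for a $\Gamma$-conjugate $V'$ of $V$. Applying Proposition \ref{separate} to $(h_Vf-h_{V'}f)\otimes f'$ proves the final assertion. \qed

\section{Application to cuspidal multiplicities}

\subsection{Proof of Theorem \ref{mult}}

Let $v\neq v'$ lie in $\Sigma$. Apply Theorem \ref{main} to $V^\vee$, $f_{\pi_v}$ and $f_{\pi_{v'}}$. By (K2) we may take $h_{V^\vee}f_{\pi_v}=f_{M_V\pi_v}$, where $\pi\mapsto f_\pi$ is extended additively. The same applies at $v'$. By \eqref{isolated}, only members of $\Pi$ contribute. They have a supercuspidal component, so $a=m$ on them. The result is
\[ m(M_V\pi_v\otimes\pi^v)=m(M_V\pi_{v'}\otimes\pi^{v'}). \]
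Together with Proposition \ref{packets}(1), this proves (1).

Regard $m$ as a linear form on $\bigotimes_{v\in\Sigma}\C[\Pi_v]$. We have just shown that an element of $R$ has the same effect on $m$ in whichever factor it is applied. The ring $R$ separates semisimple conjugacy classes, so a single element of $R$ acts as $e_s$ on all the factors. Therefore
\[ m_s(\pi):=m(e_s\pi_v\otimes\pi^v)=m\Big(\bigotimes_{w\in\Sigma}e_s\pi_w\otimes\sigma\Big) \]
is independent of $v$, and it vanishes unless $s$ meets every $S_w$. By Proposition \ref{packets}(2), we have $m_V(\pi)=\sum_sm_s(\pi)\tr(s\mid V)$.

If $V'$ is a $\Gamma$-conjugate of $V$, the last assertion of Theorem \ref{main} gives $m\circ M_V=m\circ M_{V'}$. Evaluating at $e_s\pi_v\otimes\pi^v$, we find
\[ \big(\tr(s\mid V)-\tr(s\mid V')\big)\,m_s(\pi)=0. \]
So $m_s(\pi)=0$ unless $s$ is $\Gamma$-stable. This proves (2).

For (3), only $z\in Z(\hat G)^\Gamma$ contribute. By Proposition \ref{packets}(3),
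\[ e_z\pi_v=\frac{d(\pi_v)}{\|\theta_v\|^2}\sum_{\rho\in\Pi_v}\big\langle z,\kappa(x(\rho))-\kappa(x(\pi_v))\big\rangle\,d(\rho)\,\rho . \]
Take the tensor product over $v\in\Sigma$ and apply $m$. Only coherent terms survive. Since $\pi$ is coherent too, the product of the pairings with $z$ equals $1$ on those terms. Hence (3) holds with
\[ c=|Z(\hat G)^\Gamma|\cdot m\Big(\bigotimes_{v\in\Sigma}\theta_v\otimes\sigma\Big)\Big/\prod_{v\in\Sigma}\|\theta_v\|^2 . \]
All coefficients of each $\theta_v$ are positive, so $c>0$ exactly when $m$ is nonzero on $\Pi$.

For (4), the vector $\sum_\rho d(\rho)\rho$ is a linear combination of the $\theta_u^z$, by Fourier inversion on $H^1(F_u,G)$. It is therefore fixed by $\sum_{z\text{ central}}e_z$. So we may replace $m$ by $\sum_{z\text{ central}}m_z$ on the left side of (4), and then apply (3). \qed

\section{Application to Jacquet--Langlands transfer}

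\subsection{Stability at the remaining places}

Let $w$ be a finite place. Call $f\in\cH_w$ \emph{null} if $\sum_{y\in\fa}e(y)O_y(f)=0$ for every stable class $\fa\subset Y(F_w)$. By the Weyl integration formula, this is equivalent to the following: the pushforwards of the components of $f$ to the adjoint quotient $(G/\!/G)(F_w)$, weighted by their Kottwitz signs, add up to zero. We use the same term for inner forms of a Levi subgroup.

\begin{dfn}
A function $n:\Irr_w\to\R_{\geq0}$ is \emph{stable} if it has finite support on each Bernstein component, and $\sum_\rho n(\rho)\tr(f\mid\rho)=0$ for every null $f$.
\end{dfn}

\begin{lem}\label{nstable}
Let $\Sigma$ and the packets $\Pi_v$ be as in Theorem \ref{mult}. Let $w\notin\Sigma$ be finite, and let $\sigma$ be an irreducible representation away from $\Sigma\cup\{w\}$. Then the function
\[ n(\rho)=m\Big(\bigotimes_{v\in\Sigma}\theta_v\otimes\rho\otimes\sigma\Big) \]
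is stable.
\end{lem}

\begin{proof}
The finiteness condition holds because the level is bounded on a Bernstein component. Put $f_v=\sum_{\pi\in\Pi_v}d(\pi)f_\pi$ for $v\in\Sigma$, and let $f_w$ be null. By \eqref{isolated} and Proposition \ref{separate}, it suffices to show that $J_\fa(f)=0$ for all $\fa$, whatever the remaining components of $f$ are.

Choose a finite place $u\in\Sigma$. We may assume that $\fa$ is elliptic at $u$. By (K2) and \eqref{stable}, we have $O_{y_u}(f_u)=C\,e(y_u)$, with $C$ constant on the stable class.

In \eqref{prestab}, fix the components of $y$ away from $u$ and $w$. The map $H^1(F_u,T)=X_*(T)_{\Gamma_u}\to X_*(T)_\Gamma$ is surjective. So the number of $y_u$ with $\obs(y)=0$ is independent of $y_w$. Since $\varepsilon$ is a character of $X_*(T)_\Gamma$, the product $e(y_u)e(y_w)$ is the same for all such pairs $(y_u,y_w)$. The sum over these pairs is therefore a multiple of $\sum_{y_w}e(y_w)O_{y_w}(f_w)$, which is zero.
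\end{proof}

\subsection{A local transfer statement}

\begin{pro}\label{localJL}
Let $n$ be stable, and let $\rho$ be an irreducible representation of $G_x(F_w)$ with $n(\rho)>0$. Let $Q=LU$ be a parabolic subgroup such that the normalized Jacquet module $r_Q\rho$ has a supercuspidal constituent $\eta$. Suppose $x'\neq x$, and that $G_{x'}$ has a rational parabolic subgroup $Q'=L'U'$ of the same type. Then there is an irreducible representation $\rho'$ of $G_{x'}(F_w)$ with $n(\rho')>0$ and $\varphi_{\rho'}=\varphi_\rho$.
\end{pro}

\begin{proof}
Write $k=F_w$. The pairs $(Q,L)$ and $(Q',L')$ arise from one parabolic pair of $G$ by twisting with torsors under its Levi factor. Thus $L'=L_b$ for some $b\in H^1(k,L)$. We have $e(L)=e(G_x)$ and $e(L')=e(G_{x'})$ \cite{Kot83}. Define
\[ n_L(\zeta)=\sum_{x(\pi)=x}n(\pi)\,[r_Q\pi:\zeta],\qquad N_L(f)=\sum_\zeta n_L(\zeta)\tr(f\mid\zeta), \]
and define $n_{L'}$ and $N_{L'}$ in the same way. Both $n_L$ and $n_{L'}$ have finite support on each Bernstein component, and $n_L(\eta)>0$.

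\emph{Step 1. If $(f,f')$ is a null pair of test measures on $L(k)$ and $L'(k)$, then $N_L(f)+N_{L'}(f')=0$.}

We use the ascent of test functions, as in \cite[\S3]{Shin}. Call $l\in L(k)$ contracting if all its eigenvalues on $\operatorname{Lie}U$ have absolute value less than $1$. Assume first that $f$ and $f'$ are supported on contracting elements.

The map $(g,l)\mapsto glg^{-1}$ is a submersion where $l$ is contracting. Let $\beta$ be a test measure of mass $1$ on $G_x(k)$. The pushforward $\tilde f$ of $\beta\otimes\delta_Q^{-1/2}f$ is then a test measure on $G_x(k)$. Casselman's formula \cite{Cas77} gives $\Theta_\pi=\delta_Q^{1/2}\Theta_{r_Q\pi}$ at regular contracting elements. Hence $\tr(\tilde f\mid\pi)=\tr(f\mid r_Q\pi)$. Define $\tilde f'$ likewise.

The modulus character and the map to $G/\!/G$ both factor through $L/\!/L=L'/\!/L'$. So $\tilde f+\tilde f'$ is null, and the claim follows from the stability of $n$.

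In general, translate $f$ and $f'$ by $t^j$, where $t$ is a contracting element of the common center of $L$ and $L'$. The translated pair is null, and it has contracting support for large $j$. The value of $N_L+N_{L'}$ on it has the form $\sum_ic_i\alpha_i^j$, with finitely many $\alpha_i\in\C^\times$. This vanishes for large $j$, and hence for $j=0$.

\emph{Step 2. Construction of null pairs.}

Choose $\mu$ with image $\kappa(b)$. Let $f$ be a test measure in the Bernstein block of $\eta$. Its nonelliptic orbital integrals vanish. Let $f'$ be given by Theorem \ref{HKW}(2). We claim that $(\dim V_\mu\cdot f,\,-f')$ is null.

Define a function on the elliptic classes of $L'(k)$ by
\[ \Psi(y')=e(L)e(L')\sum_\lambda\dim V_\mu[\lambda]\,O_{y'-\lambda}(f). \]
By Theorem \ref{HKW}(1) and Weyl integration, $\tr(f'\mid\zeta)=\langle\Theta_\zeta,\Psi\rangle$ for all $\zeta$. In particular $f'$ has trace zero on properly induced representations, so its nonelliptic orbital integrals vanish. It follows that $O(f')-\Psi$ is orthogonal to every character.

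Any locally constant, compactly supported function on the elliptic classes is the orbital integral of a cuspidal measure. By \cite[Theorem 5.1]{Art93}, it is therefore an integral of tempered virtual characters over a compact family. Hence $O(f')=\Psi$. Summing over a stable class proves the claim.

\emph{Step 3. Conclusion.}

Choose $f$ in the block of $\eta$ with trace $1$ on $\eta$, and with trace $0$ on the finitely many other members of that block in the support of $n_L$. Let $f'$ be as in Step 2, and let $z\in\mathcal Z^{\mathrm{spec}}(L)=\mathcal Z^{\mathrm{spec}}(L')$. By Theorem \ref{HKW}(3), the measure $zf'$ is attached to $zf$ in the same way. Steps 1 and 2 give
\[ \sum_{\zeta}n_{L'}(\zeta)\tr(f'\mid\zeta)\,z(\varphi_\zeta)=\dim V_\mu\cdot n_L(\eta)\,z(\varphi_\eta). \]
The sum is finite and $z$ is arbitrary. By linear independence of characters, there is some $\zeta$ with $n_{L'}(\zeta)>0$ and $\varphi_\zeta=\varphi_\eta$. It occurs in $r_{Q'}\rho'$ for some $\rho'$ with $n(\rho')>0$. Compatibility with parabolic induction gives $\varphi_{\rho'}=\varphi_\rho$.
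\end{proof}

\subsection{Proof of Theorem \ref{JL}}

For $v\in\Sigma$, let $\Pi_v$ be the packet of $\pi_v$. Let $w\notin\Sigma$ be a place with $x_w\neq x'_w$; it is finite by hypothesis. Apply Lemma \ref{nstable} with $\sigma=\pi^{\Sigma,w}$. The resulting stable function $n$ is positive at $\pi_w$. Proposition \ref{localJL} provides a representation $\pi'_w$ of $G_{x'_w}(F_w)$ with the same parameter and with $n(\pi'_w)>0$. So $\pi'_w\otimes\pi^{\Sigma,w}$ is the prime-to-$\Sigma$ part of a cusp form whose components in $\Sigma$ lie in the packets $\Pi_v$.

Repeat this at each of the finitely many such $w$. We obtain a representation $\sigma'$ of $G_{x'}(\A^\Sigma)$ that satisfies (1) and (2) outside $\Sigma$, and for which the constant $c$ of Theorem \ref{mult} is positive.

By Proposition \ref{packets}(4), we may choose $\pi'_v\in\Pi_v$ on the form $x'_v$ for each $v\in\Sigma$. The representation $\bigotimes_{v\in\Sigma}\pi'_v\otimes\sigma'$ is coherent, so the right side of Theorem \ref{mult}(4) is positive. We therefore obtain a cusp form after changing $\pi'_u$ within its packet, on the same inner form, at one finite place $u\in\Sigma$. \qed

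\appendix
\section{Some representation theory}

\subsection{Detecting spherical representations}

Let $G$ be split and adjoint over a $p$-adic field $k$ with uniformizer $\varpi$. Fix a Borel pair $(B,T)$, a hyperspecial subgroup, and the corresponding Iwahori subgroup $I$. For strictly dominant $\lambda\in X_*(T)$, let $g_\lambda$ be the restriction of a Haar measure to $I\lambda(\varpi)I$. The next lemma is known to experts, and we include a proof for completeness. Its second part fails for $\mathrm{SL}_2$.

\begin{lem}\label{iwahori}
The measure $g_\lambda$ is supported on strongly regular elements. Let $\sum c(\rho)\rho$ be a finite combination of irreducible representations with $I$-fixed vectors, on which every $g_\lambda$ has trace zero. Then $c(\rho)=0$ for all spherical $\rho$.
\end{lem}

\begin{proof}
If $g\in I\lambda(\varpi)I$, then $g^j\in I\lambda(\varpi)^jI$ for all $j\geq1$. Compute spectral radii in the highest weight representations. This shows that the semisimple part of $g$ is conjugate to an element of $T(\bar k)$ of valuation $\lambda$. No root is trivial on that element, and no nontrivial Weyl element fixes it. So $g$ is strongly regular.

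Up to a nonzero factor independent of $\rho$, the trace of $g_\lambda$ on $\rho$ is the trace of $\lambda(\varpi)$ on $r_B\rho$ \cite[\S2]{Cas80}. Characters of $X_*(T)$ remain linearly independent on the strictly dominant cone. Hence $\sum c(\rho)r_B\rho=0$ in the Grothendieck group. By conjugation, the same holds for the opposite Borel subgroup $\bar B$. It is now enough to find, for each spherical $\rho$, a character that occurs in $r_{\bar B}\rho$ but not in $r_{\bar B}\rho'$ for any other irreducible $\rho'$.

Write $\rho$ as a constituent of the normalized induction $i_B^G\chi$, with $\chi$ unramified and $|\chi|$ in the closed positive chamber. Let $P=MN$ be the standard parabolic subgroup defined by $|\chi|$. The representation $\tau=i_{B\cap M}^M\chi$ is a twist of a unitary unramified principal series. It is irreducible by Kato's criterion \cite{Kato}, because $\hat M$ has simply connected derived group and so has connected semisimple centralizers. Thus $i_B^G\chi=i_P^G\tau$ is a standard module.

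By the Gindikin--Karpelevich formula \cite[\S3]{Cas80}, the intertwining operator to $i_{\bar P}^G\tau$ does not kill the spherical vector. So $\rho$ is the Langlands quotient, and it embeds in $i_{\bar P}^G\tau$. Therefore $r_{\bar P}\rho$ surjects onto $\tau$, and $r_{\bar B}\rho$ contains $\sum_{w\in W_M}w\chi$.

The stabilizer $W_\chi$ lies in $W_M$, so $\chi$ occurs at least $|W_\chi|$ times in $r_{\bar B}\rho$. This is its full multiplicity in $r_{\bar B}i_B^G\chi$. Any irreducible representation with $\chi$ in its Jacquet module is a constituent of $i_B^G\chi$, and so must be $\rho$.
\end{proof}

\end{document}
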